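\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,amsfonts}

\newtheorem{lem}{Lemma}[section]
\newtheorem{propn}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Ex}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\FF}{\mathcal F}
\newcommand{\VE}{\varepsilon}
\newcommand{\A}{\alpha}
\newcommand{\B}{\beta}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{Rectangles in sets of positive measure and a sharp sublevel set estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle two problems left open by Carbery, Christ and Wright in 1999. The first asks whether every subset of $[0,1]^2$ of measure $\alpha$ contains the corners of an axis-parallel rectangle of area at least $c\alpha^2$. The answer is no: we construct open sets of measure $\alpha$ in which all such rectangles have area $O(\alpha^2/\log\log\log(1/\alpha))$. The construction works in every product $[0,1]^{d_1}\times[0,1]^{d_2}$.

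The second concerns the estimate that a positive answer would have implied, namely that $|\{|u|\leq\varepsilon\}|\leq C\varepsilon^{1/2}$, with an absolute constant $C$, whenever $\partial_x\partial_yu\geq1$ on $[0,1]^2$. We prove that this sharp estimate is nevertheless true.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

By a \emph{rectangle} in $\R^{d_1}\times\R^{d_2}$ we mean a configuration
\[\{x,x'\}\times\{y,y'\}=\{(x,y),(x',y),(x,y'),(x',y')\},\]
and by its \emph{size} we mean the number $|x-x'|^{d_1}|y-y'|^{d_2}$. When $d_1=d_2=1$ the size is the area.

Building on Bourgain's theorem on simplices \cite{B}, Lyall and Magyar \cite{LM} proved that if $d_1,d_2\geq2$, then a set of positive upper Banach density in $\R^{d_1}\times\R^{d_2}$ contains rectangles of any given shape at all large scales; see \cite{DK,LM2} for extensions. They deduce this from a compact statement: a subset of $[0,1]^{d_1}\times[0,1]^{d_2}$ of measure $\A$ contains such a rectangle at one of any $J(\A)$ lacunary scales. A basic quantitative question behind results of this kind is how large a rectangle the measure $\A$ forces.

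Even if the shape is left free, one cannot expect size larger than a multiple of $\A^2$. To see this, divide the two factors into $k$ equal cubes $Q_i$ and $Q_i'$ and consider $\bigcup_iQ_i\times Q_i'$. Carbery, Christ and Wright showed that this example is optimal up to a logarithm.

\begin{thm}[Carbery, Christ and Wright \cite{CCW}]\label{CCW}
If $A\subseteq[0,1]^2$ has measure $\A\in(0,1/2]$, then $A$ contains a rectangle of area at least $c\,\A^2/\log(1/\A)$, where $c>0$ is an absolute constant.
\end{thm}

The proof is short and works for all $d_1,d_2$. Write $A_x=\{y:(x,y)\in A\}$. If all rectangles in $A$ have size at most $\delta$, then by Cauchy--Schwarz
\be\label{CS}
\A^2\leq\iint|A_x\cap A_{x'}|\,dx\,dx'\leq C\iint\min\Bigl\{1,\frac{\delta}{|x-x'|^{d_1}}\Bigr\}\,dx\,dx'\leq C'\delta\log(2+1/\delta).
\ee

The question from \cite{CCW} of whether the logarithm in Theorem \ref{CCW} can be removed is often called Carbery's rectangle problem, and it appears in Green's list \cite{G}. Katz \cite{Ka} removed the logarithm under the stronger hypothesis that $A$ also avoids axis-parallel hexagons, possibly self-crossing, of large unsigned area. Keleti \cite{Ke} related the problem to covering properties of rectangles, and Katz, Krop and Maggioni \cite{KKM} studied its analogue for boxes.

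The problem arose in the search for a two-dimensional van der Corput lemma. If $u\in C^2([0,1]^2)$ satisfies $\partial_x\partial_yu\geq1$, then
\be\label{Monge}
u(x',y')-u(x',y)-u(x,y')+u(x,y)\geq(x'-x)(y'-y)\qquad\text{whenever $x<x'$ and $y<y'$}.
\ee
Every rectangle in the sublevel set $\{|u|\leq\VE\}$ therefore has area at most $4\VE$, and \eqref{CS} gives
\be\label{old}
|\{|u|\leq\VE\}|\leq C\,\VE^{1/2}\bigl(\log(1/\VE)\bigr)^{1/2}
\ee
for $0<\VE\leq1/2$. The point of \eqref{old} is that $C$ is absolute, with no upper bound assumed on any derivative of $u$. The example $u=(x+y-1)^2/2$ shows that the power $\VE^{1/2}$ is optimal. To the best of our knowledge it has remained open whether the logarithm in \eqref{old} is necessary; see \cite{CCW,St}.

\subsection{Main Results}

We answer both questions, and the two answers are different. For general sets some loss is unavoidable.

\begin{thm}\label{Rect}
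Let $d_1,d_2\geq1$. For every $0<\A\leq10^{-6}$ there is an open set $A\subseteq[0,1]^{d_1}\times[0,1]^{d_2}$ with $|A|=\A$ such that every rectangle $\{x,x'\}\times\{y,y'\}\subseteq A$ satisfies
\[|x-x'|^{d_1}|y-y'|^{d_2}\leq C_{d_1,d_2}\,\frac{\A^2}{\log\log\log(1/\A)}.\]
\end{thm}

In particular, there is no $c>0$ such that every subset of $[0,1]^2$ of measure $\A$ contains a rectangle of area at least $c\A^2$. For sublevel sets, on the other hand, there is no loss at all.

\begin{thm}\label{Sub}
There is an absolute constant $C$ with the following property. If $u:[0,1]^2\to\R$ is continuous and satisfies \eqref{Monge}, then
\[|\{(x,y)\in X\times Y\,:\,|u(x,y)|\leq\VE\}|\leq C\,\bigl(\VE\,|X|\,|Y|\bigr)^{1/2}\]
for all $\VE>0$ and all measurable $X,Y\subseteq[0,1]$.

In particular, if $u\in C^2([0,1]^2)$ and $\partial_x\partial_yu\geq1$, then $|\{|u|\leq\VE\}|\leq C\VE^{1/2}$.
\end{thm}

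Theorem \ref{Rect} shows that a proof of Theorem \ref{Sub} must use more than the absence of large rectangles. The additional input is topological. By \eqref{Monge} the graphs of $u(\cdot,y)$ and $u(\cdot,y')$ cross at most once, so they obey incidence bounds of Szemer\'edi--Trotter type \cite{SzT}. The sets in Theorem \ref{Rect} are built from planes over finite fields, where such bounds fail.

We do not determine the exact loss in the rectangle problem. Theorems \ref{CCW} and \ref{Rect} place it between $\log\log\log(1/\A)$ and $\log(1/\A)$.

\subsection{Outline of Paper}

In Section \ref{SecRect} we reduce Theorem \ref{Rect} to Proposition \ref{PropnG}, a statement about vector spaces over $\F_3$, and prove that proposition by an explicit construction. In Section \ref{SecSub} we reduce Theorem \ref{Sub} to an incidence estimate, Proposition \ref{PropnInc}, which is proved in Section \ref{SecInc}. The proofs of the two theorems are self-contained and independent of each other.

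We write $|\cdot|$ for the Lebesgue measure of a set and $\#$ for cardinality. The notation $a\lesssim b$ means $a\leq Cb$, where $C$ may depend on $d_1,d_2$ in Section \ref{SecRect} and is absolute elsewhere.

\section{Proof of Theorem \ref{Rect}}\label{SecRect}

\subsection{Reducing Theorem \ref{Rect} to a result for vector spaces over $\F_3$}

\begin{propn}[Sets with only small parallelograms]\label{PropnG}
Let $n\geq1$ be a power of $3$, let $m\geq n$ be an integer, and put
\[J=3^n-1\qquad\text{and}\qquad q=(n3^n)^{3^J}.\]
There exist a vector space $G$ over $\F_3$ with $\#G=3^mq^2$, a set $S\subseteq G$ with $\#S=2q/9$, and subspaces
\be\label{chain}
U_J\subseteq\cdots\subseteq U_1\subseteq W_1\subseteq\cdots\subseteq W_J\subseteq G
\ee
with the following properties:
\begin{itemize}
\item[(i)] $\#U_j\cdot\#W_j=q^2/n$ for every $1\leq j\leq J$.
\item[(ii)] If $s$, $s+a$, $s+b$ and $s+a+b$ all lie in $S$, then for some $j$ one of $a,b$ lies in $U_j$ and the other lies in $W_j$.
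\end{itemize}
\end{propn}

\begin{proof}[Proof that Proposition \ref{PropnG} implies Theorem \ref{Rect}]
Choose coordinates $g=(g_1,\dots,g_D)$ on $G$ in which every subspace $V$ in \eqref{chain} has the form $\{g_1=\cdots=g_k=0\}$, where $3^{-k}=\#V/\#G$.

Given $d\geq1$, cut $[0,1]^d$ into three equal boxes, cut each of these into three equal boxes, and continue for $D$ steps, running cyclically through the coordinate directions. Reading $g_i$ as the box chosen at step $i$, we assign to each $g\in G$ an open box $Q^d_g$ of volume $1/\#G$. These boxes are disjoint. The boxes present after $k$ steps have volume $3^{-k}$ and side lengths within a factor $3$ of each other. Hence, for every $V$ in \eqref{chain},
\be\label{diam}
x\in Q_g^d,\quad x'\in Q^d_{g'},\quad g'-g\in V\qquad\Longrightarrow\qquad|x-x'|^d\leq(3\sqrt d)^d\,\frac{\#V}{\#G}.
\ee

The open set
\[A=\bigcup_{g+h\in S}Q_g^{d_1}\times Q_h^{d_2}\]
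has measure $\#S/\#G=2/(3^{m+2}q)$. Suppose that $\{x,x'\}\times\{y,y'\}\subseteq A$, and let $g,g',h,h'$ index the boxes containing $x,x',y,y'$. Property (ii) applies with $s=g+h$, $a=g'-g$ and $b=h'-h$. By \eqref{diam} and (i) we obtain
\be\label{gain}
|x-x'|^{d_1}|y-y'|^{d_2}\lesssim\frac{\#U_j\cdot\#W_j}{(\#G)^2}=\frac{81}{4n}\,|A|^2.
\ee

It remains to choose the parameters. Let $\A_n=2/(3^{n+2}q)$ be the measure of $A$ when $m=n$. Then $\A_1=2\cdot3^{-12}>10^{-6}$ and $\log\log\log(1/\A_n)\lesssim n$. Given $\A$, let $n$ be the largest power of $3$ with $\A_n\geq\A$. Since $\A>\A_{3n}$ we have $\log\log\log(1/\A)\lesssim n$. Choose $m\geq n$ so that $\A\leq|A|<3\A$, and intersect $A$ with an open half-space so that its measure becomes exactly $\A$. The theorem now follows from \eqref{gain}.
\end{proof}

\subsection{Proof of Proposition \ref{PropnG}, Part I: The Construction}

A parabola over a field of odd characteristic contains no non-trivial parallelogram, a fact that goes back to the construction of Sidon sets by Erd\H{o}s and Tur\'an \cite{ET}. Our set $S$ will be a union of $J$ thickened pieces of parabolas, one over each field in a tower. We call these pieces \emph{levels}.

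Two devices keep the levels from interacting. First, the chords of different levels have different slopes. If level $j$ receives a proportion $f_j$ of the slopes, then it has about $f_jq$ points, and we need $\sum f_j\leq1$. Second, each level carries its own label. The subspace $W_j$ has to contain only the labels of the first $j$ levels, and this makes $\#U_j\cdot\#W_j$ comparable to $jf_jq^2$. The choice $f_j\approx1/(j\log J)$ then gains a factor of $\log J$.

\smallskip
\emph{Labels.} For $1\leq j\leq J$ let $k(j)\in\{1,\dots,n\}$ be the number of ternary digits of $j$. Let $e_j\in\F_3^m$ be the vector of these digits, starting from the least significant one and padded with zeros. The vectors $e_j$ are distinct. If we regard $\F_3^k$ as the span of the first $k$ coordinate vectors of $\F_3^m$, then $e_i\in\F_3^{k(j)}$ for all $i\leq j$. Put $f_j=3^{-k(j)}/n$. There are $2\cdot3^{k-1}$ integers with exactly $k$ ternary digits, so
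\be\label{sumf}
\sum_{j=1}^Jf_j=\frac23.
\ee

\smallskip
\emph{Fields.} Let $\K_0\subseteq\K_1\subseteq\cdots\subseteq\K_J$ be finite fields with $\#\K_0=n3^n$ and $[\K_j:\K_{j-1}]=3$. Write $q_j=\#\K_j$, so that $q_J=q$. For $i\leq j$ let $\Tr_{j,i}:\K_j\to\K_i$ denote the trace. It is $\K_i$-linear and surjective, and $\Tr_{j,i}\circ\Tr_{l,j}=\Tr_{l,i}$ for $i\leq j\leq l$. Since the characteristic is $3$, we also have
\be\label{vanish}
\Tr_{j,j-1}(t)=3t=0\qquad\text{for all $t\in\K_{j-1}$}.
\ee

\smallskip
\emph{Slopes.} Choose pairwise disjoint sets $\Sigma_1,\dots,\Sigma_J\subseteq\K_0$, each a coset of an additive subgroup, with
\[\#\Sigma_j=f_jq_0=3^{n-k(j)}.\]
To do so, use a basis over $\F_3$ and ternary expansions to identify $\K_0$ with $\{0,1,\dots,q_0-1\}$, and take consecutive intervals of the required lengths, starting at $0$. They fit by \eqref{sumf}. Their lengths are non-increasing powers of $3$, so each interval starts at a multiple of its length and is therefore a coset.

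The set $\Tr_{j,0}^{-1}(\Sigma_j)$ is then a coset $\gamma_j+H_j$ of an additive subgroup $H_j\subseteq\K_j$, and $\#H_j=f_jq_j$. By \eqref{vanish} we have $\K_{j-1}\subseteq H_j$. The inclusion is strict because $\#H_j\geq q_j/q_0\geq q_{j-1}^2$. We may thus fix a surjective $\F_3$-linear map $\lambda_j:H_j\to\F_3$ that vanishes on $\K_{j-1}$.

\begin{defn}[The set $S$ and the subspaces $U_j$ and $W_j$]
Let $G=\K_J\times\F_3^m\times\K_J$ and $S=S_1\cup\cdots\cup S_J$, where
\[S_j=\bigl\{(t,e_j,z)\in G\,:\,t\in H_j,\ \ \lambda_j(t)=1,\ \ \Tr_{J,j}(z)=(t+\gamma_j)^2\bigr\}.\]
Further let
\[U_j=\{0\}\times\{0\}\times\ker\Tr_{J,j}\qquad\text{and}\qquad W_j=H_j\times\F_3^{k(j)}\times\K_J.\]
\end{defn}

The inclusions \eqref{chain} follow from the transitivity of the trace and from $H_{j-1}\subseteq\K_{j-1}\subseteq H_j$. The sets $S_j$ are disjoint, and
\[\#S_j=\frac{f_jq_j}{3}\cdot\frac q{q_j}=\frac{f_jq}3,\qquad\qquad\#U_j\cdot\#W_j=\frac q{q_j}\cdot f_jq_j\,3^{k(j)}q=\frac{q^2}n.\]
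Together with \eqref{sumf} this gives $\#S=2q/9$ and property (i).

\subsection{Proof of Proposition \ref{PropnG}, Part II: Parallelograms in $S$}

Suppose that
\[s_1=s,\qquad s_2=s+a,\qquad s_3=s+b,\qquad s_4=s+a+b\]
lie in $S$, so that $s_1+s_4=s_2+s_3$. Let $t_\nu$ and $z_\nu$ be the first and last coordinates of $s_\nu$, and let $j$ be the largest index for which $S_j$ contains one of the four points. All four points lie in $W_j$, and hence so do $a$ and $b$. Two points of $S_j$ with the same first coordinate differ by an element of $U_j$. It therefore suffices to find such a pair with one member among $s_1,s_4$ and the other among $s_2,s_3$, since its difference is $\pm a$ or $\pm b$.

Observe that $\lambda_j(t_\nu)=1$ if $s_\nu\in S_j$, while otherwise $t_\nu\in\K_{j-1}$ and $\lambda_j(t_\nu)=0$. The integers $0,1,2$ are distinct modulo $3$. Applying $\lambda_j$ to $t_1+t_4=t_2+t_3$ thus shows that the pairs $(s_1,s_4)$ and $(s_2,s_3)$ have the same number of entries in $S_j$. This leaves two cases.

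\smallskip
\emph{Case 1: all four points lie in $S_j$.} Applying $\Tr_{J,j}$ to $z_1+z_4=z_2+z_3$ gives
\[0=(t_1+\gamma_j)^2+(t_4+\gamma_j)^2-(t_2+\gamma_j)^2-(t_3+\gamma_j)^2=2(t_2-t_1)(t_3-t_1).\]
Hence $t_1=t_2$ or $t_1=t_3$, as required.

\smallskip
\emph{Case 2: each pair has exactly one entry in $S_j$.} After relabelling within the pairs we may assume that $s_1,s_2\in S_j$. The middle coordinate of $s_3-s_4=s_1-s_2$ is then zero. Since the labels are distinct, $s_3$ and $s_4$ lie in the same $S_i$, where $i<j$. In particular
\[h:=t_1-t_2=t_3-t_4\in\K_i.\]
We apply $\Tr_{J,i}=\Tr_{j,i}\circ\Tr_{J,j}$ to $z_1-z_2=z_3-z_4$. As $\Tr_{j,i}$ is $\K_i$-linear, this yields
\[h\,\Tr_{j,i}(t_1+t_2+2\gamma_j)=h\,(t_3+t_4+2\gamma_i).\]
If $h\neq0$, we may divide by $2h$ and apply $\Tr_{i,0}$ to obtain
\[\Tr_{j,0}\Bigl(\gamma_j+\frac{t_1+t_2}2\Bigr)=\Tr_{i,0}\Bigl(\gamma_i+\frac{t_3+t_4}2\Bigr).\]
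The left side lies in $\Sigma_j$ and the right side lies in $\Sigma_i$, which is impossible. Hence $t_1=t_2$.

This proves (ii), and completes the proofs of Proposition \ref{PropnG} and Theorem \ref{Rect}.\qed

\section{Proof of Theorem \ref{Sub}}\label{SecSub}

From now on $u$ denotes a continuous function that satisfies \eqref{Monge} on a product of two compact intervals, which may have any lengths. This hypothesis is symmetric in the two variables. It implies that
\be\label{small}
\{x,x'\}\times\{y,y'\}\subseteq\{|u|\leq2\}\qquad\Longrightarrow\qquad|x-x'|\,|y-y'|\leq8.
\ee
For $E\subseteq\R^2$ we call $E_x=\{y:(x,y)\in E\}$ a \emph{column} and $E^y=\{x:(x,y)\in E\}$ a \emph{row} of $E$. It suffices to prove Theorem \ref{Sub} for Borel sets, and all sets whose measure we take below are Borel.

\subsection{Reducing Theorem \ref{Sub} to a result for sets with bounded rows and columns}

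\begin{propn}[Sets with bounded rows and columns]\label{PropnReg}
Let $\mu\geq1$ and $|X|=|Y|=N$. If all rows and columns of a set $E\subseteq\{|u|\leq1\}\cap(X\times Y)$ have measure at most $256\mu$, then
\[|E|\leq6\mu N+CN,\]
where $C$ is an absolute constant.
\end{propn}

\begin{proof}[Proof that Proposition \ref{PropnReg} implies Theorem \ref{Sub}]
If $a,b>0$ and $ab=\VE$, then $\VE^{-1}u(ax,by)$ again satisfies \eqref{Monge}. We may therefore assume that $\VE=1$, at the cost of changing the domain. Put $E_0=\{|u|\leq1\}$ and
\[M=\sup_{|X|,|Y|>0}\frac{|E_0\cap(X\times Y)|}{(|X|\,|Y|)^{1/2}}.\]
This is finite because the domain is bounded. We must show that $M\lesssim1$, and may assume that $M\geq32$.

Choose $X$ and $Y$ for which the ratio is at least $M/2$. After a further rescaling with $ab=1$, which does not change $M$, we have $|X|=|Y|=N$. Let $X'$ be the set of $x\in X$ with $|(E_0)_x\cap Y|>8M$. Then
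\[8M|X'|\leq|E_0\cap(X'\times Y)|\leq M(|X'|N)^{1/2},\]
so $|X'|\leq N/64$ and $|E_0\cap(X'\times Y)|\leq MN/8$. Define $Y'$ symmetrically, and set
\[E=E_0\cap\bigl((X\setminus X')\times(Y\setminus Y')\bigr)\qquad\text{and}\qquad\mu=M/32.\]
The rows and columns of $E$ have measure at most $256\mu$, while $|E|\geq MN/4=8\mu N$. Proposition \ref{PropnReg} gives $2\mu\leq C$.
\end{proof}

\subsection{An Incidence Estimate}

The next result is the only place where we use more about $u$ than \eqref{small}. It gives a power saving for subsets of $\{|u|\leq1\}$ whose columns are spread out over a long range of scales.

\begin{propn}[Sets with non-concentrated columns]\label{PropnInc}
Let $1/2\leq\ell\leq L$ and $\B>0$. Suppose that $|X|\leq768L$ and that $Y$ lies in an interval of length $L$.

If $F\subseteq\{|u|\leq1\}\cap(X\times Y)$ satisfies
\be\label{Frost}
|F_x\cap I|\leq\B\,\frac{|I|}L
\ee
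for every $x$ and every interval $I$ with $|I|\geq\ell$, then
\[|F|\lesssim(1+\B)\,(\ell/L)^{1/5}\,\bigl(|X|+|Y|\bigr).\]
\end{propn}

We prove this in Section \ref{SecInc}. In the rest of the present section we deduce Proposition \ref{PropnReg} by splitting $E$ into pieces whose rows and columns are automatically non-concentrated.

\subsection{Proof of Proposition \ref{PropnReg}, Part I: A Decomposition by Scales}

Let $E$, $X$, $Y$ and $\mu$ be as in Proposition \ref{PropnReg}. A \emph{dyadic} number is an element of $2^{\mathbb Z}$.

\begin{defn}[The four scales of a point]
For $(x,y)\in E$ let $\mathbf T_1(x,y)$ and $\mathbf T_2(x,y)$ be the least dyadic numbers $T$ for which, respectively,
\[|E^y\cap[x-T,x+T]|\geq\mu\qquad\text{and}\qquad|E_x\cap[y-T,y+T]|\geq\mu.\]
For $x\in X$ and $y\in Y$ let $\boldsymbol\ell_1(x)$ and $\boldsymbol\ell_2(y)$ be the least dyadic numbers $\ell$ for which, respectively,
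\[|\{y'\in E_x\,:\,\mathbf T_1(x,y')\leq\ell\}|\geq2\mu\qquad\text{and}\qquad|\{x'\in E^y\,:\,\mathbf T_2(x',y)\leq\ell\}|\geq2\mu.\]
A scale is set equal to $\infty$ if no such dyadic number exists.
\end{defn}

All four scales are at least $\mu/2\geq1/2$, and they are Borel functions by Fubini's theorem.

The points with $\mathbf T_1=\infty$ lie in rows of measure less than $\mu$, so they have total measure at most $\mu N$. In each row, the points with $\mathbf T_2(x,y)<\boldsymbol\ell_2(y)$ have measure at most $2\mu$. This follows from minimality if $\boldsymbol\ell_2(y)$ is finite, and from monotone convergence otherwise. The same statements hold with the variables exchanged. Thus, outside a set of measure at most $6\mu N$, every point of $E$ satisfies
\[\boldsymbol\ell_1(x)\leq\mathbf T_1(x,y)<\infty\qquad\text{and}\qquad\boldsymbol\ell_2(y)\leq\mathbf T_2(x,y)<\infty.\]

For dyadic numbers $\ell_1\leq T_1$ and $\ell_2\leq T_2$, all at least $1/2$, let $F(\ell_1,\ell_2,T_1,T_2)$ be the set of points of $E$ whose four scales take these values. It is contained in $X_{\ell_1}\times Y_{\ell_2}$, where
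\[X_{\ell_1}=\{x\in X:\boldsymbol\ell_1(x)=\ell_1\}\qquad\text{and}\qquad Y_{\ell_2}=\{y\in Y:\boldsymbol\ell_2(y)=\ell_2\}.\]

\begin{lem}[Decay in the ratios of the scales]\label{decay}
If $\Gamma=\max\{T_1/\ell_1,\,T_2/\ell_2,\,T_1/T_2,\,T_2/T_1\}$, then
\[|F(\ell_1,\ell_2,T_1,T_2)|\lesssim\Gamma^{-1/15}\bigl(|X_{\ell_1}|+|Y_{\ell_2}|\bigr).\]
\end{lem}

Proposition \ref{PropnReg} follows by summation. Once either $\ell_1$ or $\ell_2$ is fixed, at most $(2k+1)^3$ quadruples have $\Gamma=2^k$. Hence
\[|E|-6\mu N\lesssim\sum_{k\geq0}(2k+1)^3\,2^{-k/15}\Bigl(\sum_{\ell_1}|X_{\ell_1}|+\sum_{\ell_2}|Y_{\ell_2}|\Bigr)\lesssim N.\]

\subsection{Proof of Proposition \ref{PropnReg}, Part II: Non-concentration}

It remains to prove Lemma \ref{decay}. Fix $F=F(\ell_1,\ell_2,T_1,T_2)$. For an interval $I$, let $3I$ be the concentric closed interval of three times the length, and put
\[\HH(I)=\{x\,:\,|E_x\cap3I|\geq\mu\}.\]
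The rows of $E$ have measure at most $256\mu$, so Chebyshev's inequality gives
\be\label{heavy}
|\HH(I)|\leq768\,|I|.
\ee
By the definition of $\mathbf T_2$ we also have
\be\label{inH}
(x,y)\in E,\quad y\in I,\quad\mathbf T_2(x,y)\leq|I|\qquad\Longrightarrow\qquad x\in\HH(I).
\ee

\begin{lem}[The columns of $F$ are non-concentrated]\label{nonconc}
For every $x$ and every interval $I$ with $|I|\geq\ell_2$ we have $|F_x\cap I|\lesssim|I|/T_1$.
\end{lem}

\begin{proof}
Let $Z=\{x'\in\HH(I):|x'-x|>T_1/2\}$ and let $y\in F_x\cap I$. Since $\boldsymbol\ell_2(y)=\ell_2$, the set of $x'\in E^y$ with $\mathbf T_2(x',y)\leq\ell_2$ has measure at least $2\mu$. By \eqref{inH} this set lies in $\HH(I)$. Since $\mathbf T_1(x,y)=T_1$, the part of it within distance $T_1/2$ of $x$ has measure less than $\mu$. Therefore $|E^y\cap Z|\geq\mu$.

We integrate this over $y\in F_x\cap I$. By \eqref{small} we have $|E_x\cap E_{x'}|\leq16/T_1$ for all $x'\in Z$, so
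\[\mu\,|F_x\cap I|\leq\int_Z|E_x\cap E_{x'}|\,dx'\leq\frac{16}{T_1}\,|\HH(I)|.\]
The lemma follows from \eqref{heavy} and the assumption $\mu\geq1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{decay}]
Partition $\R$ into intervals $I$ of length $T_2$, and put
\[F(I)=F\cap(\R\times I),\qquad X(I)=X_{\ell_1}\cap\HH(I),\qquad Y(I)=Y_{\ell_2}\cap I.\]
Then $F(I)\subseteq X(I)\times Y(I)$ by \eqref{inH}, and $|X(I)|\leq768T_2$ by \eqref{heavy}. Since $\sum_I|E_x\cap3I|=3|E_x|\leq768\mu$, each $x$ lies in at most $768$ of the sets $\HH(I)$. Writing $\sigma=|X_{\ell_1}|+|Y_{\ell_2}|$, we conclude that
\be\label{overlap}
\sum_I\bigl(|X(I)|+|Y(I)|\bigr)\lesssim\sigma.
\ee

We estimate $|F(I)|$ in two ways. Lemma \ref{nonconc} directly gives $|F(I)|\lesssim(T_2/T_1)|X(I)|$. It also shows that Proposition \ref{PropnInc} applies to $F(I)$ with $\ell=\ell_2$, $L=T_2$ and $\B=CT_2/T_1$. Summing both estimates with the help of \eqref{overlap}, we obtain
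\[|F|\lesssim\frac{T_2}{T_1}\,\sigma\qquad\text{and}\qquad|F|\lesssim\Bigl(1+\frac{T_2}{T_1}\Bigr)\Bigl(\frac{\ell_2}{T_2}\Bigr)^{1/5}\sigma.\]
By symmetry both bounds also hold with the indices $1$ and $2$ exchanged. Let $\Lambda=\max\{T_1/T_2,T_2/T_1\}$ and $K=\max\{T_1/\ell_1,T_2/\ell_2\}$, so that $\Gamma=\max\{\Lambda,K\}$. Then
\[|F|\lesssim\min\{\Lambda^{-1},\Lambda K^{-1/5}\}\,\sigma\leq\Lambda^{-2/3}\bigl(\Lambda K^{-1/5}\bigr)^{1/3}\sigma\leq\Gamma^{-1/15}\sigma.\qedhere\]
\end{proof}

\section{Proof of Proposition \ref{PropnInc}}\label{SecInc}

We adapt the proof of the Szemer\'edi--Trotter theorem given by Clarkson, Edelsbrunner, Guibas, Sharir and Welzl \cite{CEGSW}: we divide $X$ into cells and apply Cauchy--Schwarz in each cell. We may assume that $X\times Y$ lies in the domain of $u$ and has positive measure.

\subsection{A Cell Decomposition}

\begin{lem}[Cell decomposition]\label{cells}
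For every integer $r\geq1$ there is a partition of $X$, up to a null set, into $O(r^2)$ cells $P$, together with sets $Y_P\subseteq Y$, with the following properties:
\begin{itemize}
\item[(i)] If $y\in Y\setminus Y_P$ and $|u(x,y)|\leq1$ for some $x\in P$, then $|u(x',y)|\leq2$ for all $x'\in P$.
\item[(ii)] $\displaystyle\sum_P|Y_P|\lesssim r\,|Y|$ \ and \ $\displaystyle\sum_P|P|\,|Y_P|\lesssim\frac{|X|\,|Y|}r$.
\end{itemize}
\end{lem}

\begin{proof}[Proof that Lemma \ref{cells} implies Proposition \ref{PropnInc}]
Let $K=L/\ell$. If $|X|\leq K^{-1/2}$, then $|F|\leq K^{-1/2}|Y|$ and we are done, so assume that $|X|>K^{-1/2}$. Apply Lemma \ref{cells} with $r=\lceil(\ell|X|)^{1/2}\rceil$ and discard the cells of measure zero. Since $|X|\leq768L$ and $L\geq\ell\geq1/2$, we have
\be\label{r}
\frac{\ell|X|}r\leq r\lesssim(\ell L)^{1/2}=LK^{-1/2}.
\ee
For each cell put $F_P'=F\cap(P\times(Y\setminus Y_P))$ and $F_P''=F\cap(P\times Y_P)$.

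We first treat $F'_P$. The diameter of $P$ is at least $|P|$. By (i) and \eqref{small}, the second coordinates of the points of $F_P'$ therefore lie in an interval of length $8/|P|$. Enlarging this interval to length $\ell+8/|P|$ and using \eqref{Frost}, we get $|F_P'|\leq\B(\ell|P|+8)/L$. Since $r^2\lesssim\ell|X|+1$ and $1/L\leq2/K$, it follows that
\be\label{first}
\sum_P|F_P'|\lesssim\B\,\frac{\ell|X|+r^2}L\lesssim\B\,\frac{|X|+1}K\lesssim\B K^{-1/2}|X|.
\ee

We now treat $F_P''$. The set $F_x\cap F_{x'}$ lies in an interval of length $L$ and, by \eqref{small}, in an interval of length $8/|x-x'|$. Hence \eqref{Frost} gives
\[|F_x\cap F_{x'}|\leq\frac\B L\min\Bigl\{L,\ \ell+\frac8{|x-x'|}\Bigr\}.\]
Integrating separately over $|x-x'|>1/\ell$ and $|x-x'|\leq1/\ell$, we find that for every $x$
\[\int_P|F_x\cap F_{x'}|\,dx'\lesssim\frac\B L\bigl(\ell|P|+\log2K\bigr).\]
Cauchy--Schwarz in $y$ now shows that
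\[|F_P''|^2\leq|Y_P|\int|F^y\cap P|^2\,dy=|Y_P|\iint_{P\times P}|F_x\cap F_{x'}|\,dx\,dx'\lesssim\frac\B L\,|P|\,|Y_P|\bigl(\ell|P|+\log2K\bigr).\]
Applying Cauchy--Schwarz to the sum over cells, and then (ii) and \eqref{r}, we obtain
\begin{align*}
\Bigl(\sum_P|F_P''|\Bigr)^2&\lesssim\frac\B L\,|X|\sum_P|Y_P|\bigl(\ell|P|+\log2K\bigr)\\
&\lesssim\frac\B L\,|X|\,|Y|\Bigl(\frac{\ell|X|}r+r\log2K\Bigr)\lesssim\B K^{-1/2}(\log2K)\,|X|\,|Y|.
\end{align*}
Since $K^{-1/4}(\log2K)^{1/2}\lesssim K^{-1/5}$, this and \eqref{first} prove the proposition.
\end{proof}

\subsection{Proof of Lemma \ref{cells}}

We use the random sampling method of Clarkson and Shor \cite{CS}, in the form known as backwards analysis \cite{Se}. To account for the thickness of the sublevel set, the sampled curves are shifted vertically by random amounts.

Let $[a,b]$ be the range of the first variable of $u$. Call a finite family $\FF$ of continuous functions on $[a,b]$ \emph{generic} if the difference of any two of them is strictly monotone, no two agree at $a$ or $b$, and no two distinct pairs cross at the same abscissa.

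\begin{defn}[Trapezoids]
Let $\FF$ be generic and let $g,h\in\FF\cup\{-\infty,+\infty\}$. Consider the open set of all $x\in(a,b)$ such that $g(x)<h(x)$ and no other member of $\FF$ takes a value in $[g(x),h(x)]$ at $x$. For each connected component $B$ of this set, we call
\[\Delta=\{(x,z)\,:\,x\in B,\ g(x)<z<h(x)\}\]
a \emph{trapezoid} of $\FF$.
\end{defn}

We need three properties of trapezoids.
\begin{itemize}
\item[(a)] The trapezoids of $\FF$ are disjoint connected open sets that meet none of the graphs. They cover every point of $(a,b)\times\R$ that lies on no graph and whose abscissa is not that of a crossing.
\item[(b)] If $\FF$ has $k$ members and $\chi\leq\binom k2$ crossings, then it has exactly $k+1+3\chi$ trapezoids. Indeed, $k+1$ trapezoids begin at $a$, and three begin at each crossing: one below, one between and one above the two curves that cross.
\item[(c)] Each trapezoid of $\FF$ is also a trapezoid of $\FF\setminus\{f\}$ for all but at most four $f\in\FF$. Indeed, at an endpoint $x$ of $B$ in $(a,b)$, either $g(x)=h(x)$ or a third function takes a value in $[g(x),h(x)]$. The trapezoid survives as long as we keep $g$, $h$ and one such function for each endpoint.
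\end{itemize}

Choose $(y_1,\tau_1),\dots,(y_r,\tau_r)$ independently and uniformly from $Y\times[-2,2]$, and put
\[g_i(x)=u(x,y_i)-\tau_i.\]
Almost surely the $y_i$ are distinct, and then the differences $g_i-g_j$ are strictly monotone by \eqref{Monge}. Each of the other conditions for genericity, once all variables but one suitable $\tau_i$ are fixed, fails for at most one value of that $\tau_i$. So $\{g_1,\dots,g_r\}$ is almost surely generic.

Let $\TT$ and $\TT'$ be the collections of trapezoids of $\{g_1,\dots,g_{r-1}\}$ and $\{g_1,\dots,g_r\}$. By (b) we have $\#\TT\leq\#\TT'\lesssim r^2$. Say that $\Delta\in\TT$ is \emph{cut} if it meets the graph of $g_r$, in which case $\Delta\notin\TT'$. By (c) and the exchangeability of $g_1,\dots,g_r$,
\be\label{cut1}
\Ex\,\#\{\Delta\in\TT:\Delta\text{ is cut}\}\leq\Ex\,\#(\TT\setminus\TT')\leq\Ex\,\#(\TT'\setminus\TT)\leq\frac4r\,\Ex\,\#\TT'\lesssim r.
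\ee
Next fix $x\in(a,b)$. By (a), the point $(x,0)$ almost surely lies in a unique $\Delta(x)\in\TT$ and a unique $\Delta'(x)\in\TT'$. If $\Delta(x)$ is cut, then $\Delta'(x)\neq\Delta(x)$ and hence $\Delta'(x)\notin\TT$. Using (c) and exchangeability again, we get
\be\label{cut2}
\mathbb P\bigl(\Delta(x)\text{ is cut}\bigr)\leq\mathbb P\bigl(\Delta'(x)\notin\TT\bigr)\leq\frac4r.
\ee

To each $\Delta\in\TT$ we associate the cell $P=\{x\in X:(x,0)\in\Delta\}$ and the set
\[Y_P=\bigl\{y\in Y\,:\,|\{\tau\in[-2,2]:\text{the graph of $u(\cdot,y)-\tau$ meets }\Delta\}|\geq1\bigr\}.\]
By Fubini's theorem, the cells almost surely partition $X$ up to a null set.

To verify (i), suppose that $y\in Y$ and $x,x'\in P$ satisfy $|u(x,y)|\leq1$ and $u(x',y)>2$. For every $\tau\in(1,2)$, the points $(x,0)$ and $(x',0)$ of $\Delta$ lie on opposite sides of the graph of $u(\cdot,y)-\tau$. Since $\Delta$ is connected, it meets this graph, and so $y\in Y_P$. If instead $u(x',y)<-2$, the same argument applies with $\tau\in(-2,-1)$.

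Finally, conditionally on $g_1,\dots,g_{r-1}$, the trapezoid $\Delta$ is cut with probability at least $|Y_P|/(4|Y|)$. Therefore \eqref{cut1}, and \eqref{cut2} integrated over $x\in X$, give
\[\Ex\sum_P|Y_P|\lesssim r\,|Y|\qquad\text{and}\qquad\Ex\sum_P|P|\,|Y_P|\leq\frac{16\,|X|\,|Y|}r.\]
By Markov's inequality, with probability at least $1/3$ neither sum exceeds three times its expectation. Any such outcome, outside the null events above, satisfies (ii). This proves Lemma \ref{cells}, and completes the proof of Theorem \ref{Sub}.\qed

\end{document}
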